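# The efficiency bound for integrated volatility under microstructure noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The efficiency bound $8\eta\int|\sigma_t|^3dt$ for estimating integrated volatility from noisy high-frequency data is known for Gaussian noise of variance $\eta^2$ and volatility that can be treated as deterministic. It has been conjectured to hold in general. We determine the bound for continuous Itô semimartingales with arbitrary leverage and non-Gaussian noise. It is $8I^{-1/2}\int|\sigma_t|^3dt$, where $I$ is the Fisher information of the noise. The conjecture is therefore true for Gaussian noise and false for every other noise law. A single estimator attains the bound without knowledge of the noise law, without moment conditions, and without regularity of the volatility. In elliptic Markov and Gaussian rough volatility models we prove a Bernstein–von Mises theorem, so no estimator does better, even one that knows the model. All results hold in any dimension with non-synchronous observations.

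## 1. Introduction

A log-price $dX_t=b_tdt+\sigma_tdW_t$ is observed at the times $i/n$ with i.i.d. errors of variance $\eta^2$. How accurately can $\int_0^1\sigma_t^2dt$ be estimated?

**Known lower bounds.** For Gaussian noise and deterministic volatility, Gloter and Jacod [GJ] found the rate $n^{1/4}$ and the parametric bound, and Reiß [R] found the semiparametric bound $8\eta\int|\sigma_t|^3dt$. Bibinger, Hautsch, Malec and Reiß [BHMR] and Holtz [Ho] treated multivariate non-synchronous Gaussian models. A Bernstein–von Mises theorem for constant volatility and Gaussian noise is in [WFK]. Lower bounds with random volatility are available when there is no noise [CDG, RSW].

**Known upper bounds.** Altmeyer and Bibinger [AB] showed that spectral estimators attain the Gaussian benchmark under stochastic volatility. They assume eight noise moments, a regular drift, and a volatility that is an Itô semimartingale or Hölder continuous of order above $1/2$. See also Jacod and Mykland [JM] and Clinet and Potiron [CP].

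The estimators of [AB] are called *quasi-efficient* because no matching lower bound was known. That the benchmark remains the bound is conjectured in [AB, Remark 1], following [JM, Remark 3.1]. According to [CP], its validity under stochastic volatility is "commonly assumed". Ogihara [O] records the corresponding gap for parametric diffusions.

**New results.** In the setting above, the bound is
$$8\,I^{-1/2}\int_0^1|\sigma_t|^3dt,\qquad I=\int (f')^2/f,$$
where $f$ is the noise density. We prove three theorems, each in the multivariate non-synchronous setting.

1. One estimator attains this variance for every unknown $f$ with $I<\infty$ and every pathwise bounded, nondegenerate volatility (Theorem 1).
2. In a *fixed, fully known* stochastic volatility model with leverage, the conditional law of the integrated volatility given the data is asymptotically normal. It is centred at our estimator and has this variance (Theorem 2). This bounds the risk of all estimators, regular or not.
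3. The bound is the exact local asymptotic minimax risk at every continuous Itô semimartingale with bounded nondegenerate coefficients (Theorem 3).

By the Cramér–Rao inequality, $I^{-1/2}\le\eta$, with equality only for Gaussian noise. For Laplace noise the quasi-efficient variance is too large by the factor $\sqrt2$, and the factor is unbounded over noise laws. Cauchy noise is also covered.

**Borrowed ideas.** The estimator combines blockwise M-estimation of the price [MZ], adaptive location estimation [S], Cox's criterion for estimating a score [C], and the steady-state Kalman filter. Its last stage is a recursive relative of the realized kernel with weight $(1+x)e^{-x}$ [BHLS]. The lower bound uses the sine basis of [R] and Malliavin calculus in the spirit of [Go]. As in [CDG], it perturbs the noise that drives the volatility. It ends by turning asymptotic equality in a van Trees inequality [GL] into Stein's characterization of the normal law.

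## 2. Model and results

We work on a filtered probability space satisfying the usual conditions, with $\mathcal F=\mathcal F_1$. The noise is defined on an extension.

**(A1)** $X_t=X_0+\int_0^tb_sds+\int_0^t\sigma_sdW_s$ takes values in $\mathbb R^d$, with $W$ a Brownian motion and $b,\sigma$ progressively measurable. With $\Sigma=\sigma\sigma^\top$, the paths of $b$, $\Sigma$ and $\Sigma^{-1}$ are almost surely bounded.

**(A2)** Component $l$ is observed on a deterministic finite set $\mathcal T_{n,l}\subset(0,1]$. There are continuous functions $\lambda_l>0$ on $[0,1]$ such that, uniformly in $s<t$,
$$\#(\mathcal T_{n,l}\cap(s,t])=(1+o(1))\,n\int_s^t\lambda_l(u)\,du+O(1).$$

**(A3)** The data $Y$ consist of $Y_t^l=X_t^l+\epsilon_t^l$, $t\in\mathcal T_{n,l}$. The $\epsilon^l_t$ are independent of each other and of $\mathcal F$. They have absolutely continuous densities $f_l$, with scores $\psi_l=-f_l'/f_l$ and $I_l=\int\psi_l^2f_l<\infty$.

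Put $R_t=\operatorname{diag}\big(1/(I_l\lambda_l(t))\big)$. Let $\Pi_t$ be the positive definite solution of
$$\Pi_tR_t^{-1}\Pi_t=\Sigma_t .$$
The target is $[X]=\int_0^1\Sigma_tdt$. For a symmetric matrix $A$, write
$$\theta=\operatorname{tr}(A[X]),\qquad \mathcal V=8\int_0^1\operatorname{tr}(A\Sigma_tA\Pi_t)\,dt .$$
For Gaussian noise, $\mathcal V$ is the variance in [BHMR] and [AB, Theorem 3].

Throughout, $\mathcal N$ is a standard normal variable independent of $\mathcal F$. We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm, $\mathbb L^p=L^p(dt\otimes\mathbb P)$, and $L=\log n$. The identity matrix is $\mathbb I$, and $M^+$ is the pseudoinverse of $M$.

**Theorem 1 (adaptive estimation).** *There are estimators $\widehat{[X]}_n$ and $\hat{\mathcal V}_n$, computed from $n$, the observation times and the data alone, with the following property. Under (A1)–(A3), for every $A$, the estimator $\hat\theta_n=\operatorname{tr}(A\widehat{[X]}_n)$ satisfies*
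$$n^{1/4}(\hat\theta_n-\theta)\to\sqrt{\mathcal V}\,\mathcal N\quad\mathcal F\text{-stably},\qquad \hat{\mathcal V}_n\to\mathcal V\quad\text{in probability}.$$
*The same limits hold if $\sigma$ is replaced at stage $n$, in the data and in $\theta$, by $\sigma^n$, provided $\sigma^n\to\sigma$ in $\mathbb L^2$ and $b,\Sigma^n,(\Sigma^n)^{-1}$ are uniformly bounded.*

Next consider two classes of models with a volatility factor $V\in\mathbb R^r$.

**(M) Elliptic Markov coefficients.** The pair $U=(X,V)$ solves $dU_t=\mathbf b_tdt+\boldsymbol\sigma(t,U_t)dW_t$. The drift $\mathbf b$ is any progressive process with bounded paths. The function $\boldsymbol\sigma$ and its space derivative are continuous, and $\boldsymbol\sigma$ has rank $d+r$ everywhere. Its first $d$ rows form $\sigma$.

**(G) Gaussian, possibly rough, factors.** Here $W=(B,B')$, and $V_t^i=\int_0^t(t-s)^{H_i-1/2}dB_s^i$ with $H_i\in(0,1)$, $i\le r$. The price satisfies
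$$dX_t=b_tdt+\alpha(t,V_t)dB_t+\beta(t,V_t)dB'_t,$$
with $b$ as in (A1). The function $\sigma=(\alpha,\beta)$ and its space derivative are continuous, and $\beta$ has rank $d$ everywhere.

In both classes we require that $\partial_v(\sigma\sigma^\top)$ maps $\mathbb R^r$ onto the symmetric matrices at every point. For $d=1$ this says that $\partial_v\Sigma\ne0$. Examples are the Heston model under the Feller condition, with $V$ the log-variance, and the rough Bergomi model. Both may have any leverage correlation in $(-1,1)$.

Put $Z_n=n^{1/4}(\theta-\hat\theta_n)$.

**Theorem 2 (Bernstein–von Mises).** *Assume (A2) and (A3), and let $X$ be of class (M) or (G). For every $A$, every integrable $\mathcal F$-measurable $F$, and all measurable functions $g_n$ with $|g_n|\le1$,*
$$\mathbb E\big[F\,g_n(Y)\,(e^{iZ_n}-e^{-\mathcal V/2})\big]\to0.\tag{B}$$

A *loss* is a bounded continuous even function $\ell$ that is nondecreasing on $[0,\infty)$.

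**Corollary.** *Assume (A1)–(A3) and (B). Let $T_n$ be arbitrary functions of the data, which may depend on the laws of $X$ and of the noise.*

*(a) The conditional law of $Z_n$ given $Y$ converges weakly, in probability, to $N(0,\mathcal V)$.*

*(b) For every loss, $\liminf_n\mathbb E\,\ell(n^{1/4}(T_n-\theta))\ge\mathbb E\,\ell(\sqrt{\mathcal V}\mathcal N)$.*

*(c) Every stable subsequential limit of $n^{1/4}(T_n-\theta)$ has the form $\sqrt{\mathcal V}\mathcal N+\mathcal R$, with $\mathcal N$ independent of $(\mathcal F,\mathcal R)$.*

Property (B) needs some hypothesis on $X$: if $\sigma$ is deterministic and known, then so is $\theta$. For general $X$ we have the following minimax statement.

Suppose $|b|\le C_0$ and the spectrum of $\Sigma$ lies in $[1/C_0,C_0]$. Write $dX=b\,dt+\Sigma^{1/2}dW$, and enlarge the space by an independent Brownian motion of dimension $d(d+1)/2$. Let $\mathcal U_\delta$ be the set of processes
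$$X'=X_0+\int b\,dt+\int(\Sigma')^{1/2}dW,$$
where $\Sigma'$ is progressive, has spectrum in $[1/(2C_0),2C_0]$, and satisfies $\|\Sigma'-\Sigma\|_{\mathbb L^2}\le\delta$. Let $\mathsf R_n(T,X')$ be the expected loss $\mathbb E\,\ell(n^{1/4}(T-\operatorname{tr}A[X']))$ when the data come from $X'$.

**Theorem 3 (exact local minimax risk).** *Under (A2) and (A3), for every such $X$ and every loss,*
$$\lim_{\delta\to0}\liminf_n\,\inf_{T}\sup_{X'\in\mathcal U_\delta}\mathsf R_n(T,X')
=\lim_{\delta\to0}\limsup_n\sup_{X'\in\mathcal U_\delta}\mathsf R_n(\hat\theta_n,X')
=\mathbb E\,\ell(\sqrt{\mathcal V}\mathcal N).$$

**Remark (infinite information).** Let $d=1$ and suppose the noise law does not have finite Fisher information. Add independent $N(0,\delta^2)$ errors to the data. The information becomes finite, and by lower semicontinuity [Hu, Section 4.4] it tends to infinity as $\delta\to0$. Theorem 1 then gives arbitrarily small variance at rate $n^{1/4}$. This agrees with the faster rate found for one-sided noise in [BJR]. Thus $8\eta\int|\sigma_t|^3dt$ can be beaten for *every* non-Gaussian noise law.

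We do not treat price jumps, dependent noise or endogenous sampling. The tuning exponents below are chosen to simplify the proof, and we make no finite-sample claims.

## 3. The estimator and proof of Theorem 1

### 3.1 Construction

Let
$$q=\lceil n^{1/24}\rceil,\quad \Delta=q^{-18},\quad\tau_j=j\Delta,\quad m=q^3,\quad\kappa=\sqrt n\,\Delta\sim q^{-6}.$$
The intervals $(\tau_{j-1},\tau_j]$ are called *cells*. Each contains of order $n\Delta\sim q^6$ observations of each component. The intervals $((i-1)/q,i/q]$ are called *epochs*. For a finite vector $y$, let $\mu_0(y)$ be the root of $\sum_i\arctan(y_i-\mu_0)=0$.

**Step 1: learn the score.** Fix a sequence in $C_c^\infty(\mathbb R)$ that starts with $0$ and is uniformly dense in $C_c(\mathbb R)$. Let $\mathcal D_n$ consist of those among its first $\lceil L\rceil$ members whose $C^2$ norm is at most $L$.

For component $l$, let $y$ be the observations in the first cell. Let $\hat\psi_l$ minimize, over $g\in\mathcal D_n$, the average of $(g^2-2g')(y_i-\mu_0(y))$. Call the minimum $-\hat I_l$, and reset $\hat I_l=1$ if it is zero. Put $\phi_l=\hat\psi_l/\hat I_l$.

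**Step 2: nonlinear pre-averaging.** In each cell $j\ge2$, divide the observations of component $l$ into consecutive groups of size $m$, discarding the remainder. Let $\bar Y_j^l$ be the average over these groups of
$$\mu(y)=\mu_0(y)+\frac1m\sum_{i=1}^m\phi_l(y_i-\mu_0(y)).$$

**Step 3: pilot estimates.** On epoch $i\ge3$, consider the increments of $\bar Y_j$ along the indices $j$ with $\tau_j\in q^{-3}\mathbb Z\cap[(i-2)/q,(i-1)/q]$. Let $\hat\Sigma$ be $q$ times the sum of their outer squares. On the first two epochs, or if this matrix is singular, put $\hat\Sigma=\mathbb I$.

Let $\hat\lambda_l$ be $q/n$ times the number of observations of component $l$ in the epoch. Define $\hat R,\hat\Pi,\hat{\mathcal V}_n$ by substitution. On cell $j$ put $\hat\Lambda_j=\hat\Pi\hat R^{-1}$ and $\Gamma_j=\kappa\hat\Lambda_j$.

**Step 4: filter.** Let $j_0=q^6$ and $P_{j_0}=0$, and let $\hat X_{j_0}$ be the average of $\bar Y_2,\dots,\bar Y_{j_0}$. For $j_0<j\le1/\Delta$, put
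$$u_j=\Gamma_j(\bar Y_j-\hat X_{j-1}),\qquad\hat X_j=\hat X_{j-1}+u_j,\qquad P_j=(\mathbb I-\Gamma_j^\top)P_{j-1}+Au_j .$$
The estimator is
$$\hat\theta_n=\sum_{j>j_0}\Big(u_j^\top Au_j+2u_j^\top(2\mathbb I-\Gamma_j^\top)P_{j-1}\Big).$$
It is linear in $A$, so it defines a symmetric matrix $\widehat{[X]}_n$.

### 3.2 Reduction to noise of variance $1/I_l$

By localization, assume that $b,\Sigma,\Sigma^{-1}$ are bounded by a constant. By shifting $X_0$ and the noise in opposite directions, assume $\mathbb E\arctan\epsilon^l_t=0$.

Index the noise by the countable set of all observation times for all $n$. Let $\mathcal G_t$ be generated by $\mathcal F_t$ and the noise up to time $t$. Write $\mathbb E_j$ for conditioning on $\mathcal G_{\tau_j}$ and $\Delta_j$ for an increment over cell $j$. To *modify* a quantity means to change it, in an adapted way, on an event whose probability tends to zero.

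We shall use the following fact.

**(P)** If progressive processes $y^n$ converge to $y$ in $\mathbb L^2$, then so do the step processes $\mathbb E_{j-1}[\Delta^{-1}\int_{\tau_{j-1}}^{\tau_j}y^n_tdt]$.

Indeed, the operation is a contraction, and the claim is clear for a fixed bounded continuous adapted process.

**Lemma 1.** *After modification, $\hat I_l\to I_l$ uniformly, and for $j\ge2$,*
$$\bar Y_j=X_{\tau_{j-1}}+c_n+\nu_j,\qquad\nu_j=\nu_j^0+\nu_j^1+\nu_j^2.$$
*Here $c_n$ is $\mathcal G_{\tau_1}$-measurable and the $\nu_j^i$ are $\mathcal G_{\tau_j}$-measurable. The term $\nu_j^0$ is centred given $\mathcal F$ and the noise outside cell $j$, and $\mathbb E_{j-1}\nu_j^1=0$. Uniformly in $j$, for every finite $p$,*
$$\mathbb E_{j-1}[\nu_j^0\nu_j^{0\top}]=\frac{R_{\tau_j}+o(1)}{n\Delta},\qquad\|\nu_j^0\|_p\le\frac{C}{\sqrt{n\Delta}},\qquad\|\nu_j^1\|_p\le CL\sqrt\Delta,\qquad\|\nu_j^2\|_p\le CL\Delta .$$

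*Proof.* Drop the index $l$. The map $\mu_0$ is smooth and translation equivariant. Differentiate its defining equation along a line $y+tx$ and use $|\arctan''|\le\arctan'$. This gives
$$|\partial_t\mu_0|\le|x|_\infty,\qquad|\partial_t^2\mu_0|\le4|x|_\infty^2.\tag{1}$$
For a vector $\epsilon$ of $k$ noise variables, Hoeffding's inequality gives
$$\mathbb P(|\mu_0(\epsilon)|>t)\le2e^{-ckt^2},\qquad0\le t\le1.\tag{2}$$

Hence the residuals in Step 1 equal $\epsilon_i+O_{\mathbb P}(q^{-3})$, uniformly in $i$. For $g\in\mathcal D_n$, the function $g^2-2g'$ has supremum and Lipschitz constant at most $CL^2$. By Chebyshev's inequality and a union bound, the criterion equals
$$\int(g^2-2g')f+o_{\mathbb P}(1)=\|g-\psi\|^2_{L^2(f)}-I+o_{\mathbb P}(1),$$
uniformly on $\mathcal D_n$. By density, $\hat I\to I$ and $\phi\to\psi/I$ in $L^2(f)$, in probability.

Replace $(\hat I,\phi)$ by a suitable deterministic pair on an exceptional event. Both convergences are then uniform, and $\|\phi\|_{C^2}\le CL$. Condition on $\mathcal G_{\tau_1}$, so that $\phi$ is fixed. Then $\mathbb E\phi'(\epsilon)=\int\phi\psi f\to1$ and $\operatorname{Var}\phi(\epsilon)\to1/I$.

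Consider a group in cell $j$, with times $t_i$, noise $\epsilon$, and $x_i=X_{t_i}-X_{\tau_{j-1}}$. By (1), its statistic is
$$X_{\tau_{j-1}}+\mu(\epsilon)+\nabla\mu(\epsilon)\cdot x+O(L|x|_\infty^2),\qquad|\nabla\mu|_1\le CL.$$
After averaging over groups, the martingale part of $x$ produces $\nu_j^1$. The drift part and the remainder produce $\nu_j^2$. Their stated properties follow from independence and the Burkholder–Davis–Gundy inequality.

In $\mu(\epsilon)$, replace $\mu_0(\epsilon)$ by $\mu_0^*=\mu_0(\epsilon)1\{|\mu_0(\epsilon)|\le1\}$. By (2), this is a modification simultaneously for all groups, and $\|\mu_0^*\|_p\le Cm^{-1/2}$. The result is
$$\mu^*=\frac1m\sum_i\phi(\epsilon_i)+\mu_0^*\Big(1-\frac1m\sum_i\phi'(\epsilon_i)\Big)+O(L|\mu_0^*|^2).$$
The last two terms are $o(m^{-1/2})$ in every $L^p$. Thus $m\operatorname{Var}\mu^*\to1/I$, and Rosenthal's inequality gives $\|\mu^*-\mathbb E\mu^*\|_p\le Cm^{-1/2}$.

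The variables $\mu^*$ of different groups are conditionally i.i.d., and different components are conditionally independent. Take $c_n=\mathbb E\mu^*$, and let $\nu_j^0$ be the cell average of $\mu^*-c_n$. ∎

The estimator is unchanged when a constant is added to all $\bar Y_j$, so we set $c_n=0$.

**Lemma 2.** *After modification, $\hat\Sigma,\hat R$ and their inverses are uniformly bounded, and $\hat\Sigma\to\Sigma$, $\hat R\to R$ in every $\mathbb L^p$, $p<\infty$. In particular $\hat{\mathcal V}_n\to\mathcal V$.*

*Proof.* The claim for $\hat R$ follows from (A2). Each $\hat\Sigma$ uses $q^2$ increments. Their signal parts have order $q^{-3/2}$ and their errors have order $q^{-3}$, in $L^4$. The errors therefore contribute $O(q^{-3/2})$ to $\hat\Sigma$ in $L^2$.

By Itô's formula, the signal contribution differs from the average of $\Sigma$ over the previous epoch by $O(q^{-1})$ in $L^2$. A union bound over the $q$ epochs shows that the largest discrepancy tends to zero in probability. We may therefore reset $\hat\Sigma$ to $\mathbb I$ whenever it leaves a suitable fixed compact set of positive definite matrices. Finally, the delayed epoch averages converge to $\Sigma$ in $\mathbb L^2$. ∎

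### 3.3 An exact identity

Put
$$e_j=X_{\tau_j}-\hat X_j,\qquad P_j^-=(\mathbb I-\Gamma_j^\top)P_{j-1},\qquad G_j=e_j^\top Ae_j+2e_j^\top P_j.$$
With $x=e_{j-1}+\Delta_jX$, we have $e_j=x-u_j$ and $P_j=P_j^-+Au_j$. Hence
$$G_j=x^\top Ax+2x^\top P_j^--u_j^\top Au_j-2u_j^\top P_j^-.$$
Expand $x$, use $\Gamma_je_{j-1}=u_j-\Gamma_j\nu_j$, and sum over $j$. This gives
$$\hat\theta_n=\sum_{j>j_0}\Big(\Delta_jX^\top A\Delta_jX+2(Ae_{j-1}+P_j^-)^\top\Delta_jX+2P_{j-1}^\top\Gamma_j\nu_j\Big)-G_{1/\Delta}+G_{j_0}.\tag{3}$$
The identity holds for arbitrary gains $\Gamma_j$. This is why the volatility needs no regularity.

### 3.4 Averaging

Let $s_j=n^{1/4}(e_j,P_j)\in\mathbb R^{2d}$. Put $s^n_t=s_{j-1}$ on cell $j>j_0$, and $s_t^n=0$ earlier. Let $\Lambda=\Pi R^{-1}$, so that $\Lambda\Pi=\Lambda R\Lambda^\top=\Sigma$. Let $\Xi$ solve $\Lambda^\top\Xi+\Xi\Lambda=A\Sigma A$. Multiplying by $\Pi$ and taking traces gives
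$$2\operatorname{tr}(\Sigma\Xi)=\operatorname{tr}(A\Sigma A\Pi).\tag{4}$$

**Lemma 3.** *For every finite $p$, $\sup_{n,j}\|s_j\|_p<\infty$. If $y^n\to y$ in $\mathbb L^2$, with vector or matrix values respectively, then in $L^1$,*
$$\int_0^1(y^n_t)^\top s_t^n\,dt\to0,\qquad\int_0^1(s_t^n)^\top y^n_ts_t^n\,dt\to\int_0^1\operatorname{tr}\big(y_t\operatorname{diag}(\Pi_t,\Xi_t)\big)dt.$$

*Proof.* Let $X^c=\int\sigma\,dW$ and $\nu_j'=\nu_j^0+\nu_j^1$. The recursion reads
$$s_j=(\mathbb I-\kappa \hat M_j)s_{j-1}+\chi_j+r_j,\qquad
\hat M_j=\begin{pmatrix}\hat\Lambda_j&0\\-A\hat\Lambda_j&\hat\Lambda_j^\top\end{pmatrix},\qquad
\chi_j=n^{1/4}\begin{pmatrix}\Delta_jX^c-\Gamma_j\nu_j'\\A\Gamma_j\nu_j'\end{pmatrix}.\tag{5}$$
By Lemma 1, the $\chi_j$ are martingale differences with $\|\chi_j\|_p\le C\sqrt\kappa$. Also $\|r_j\|_p=o(\kappa)$ and $\|s_{j_0}\|_p\le C$.

The matrices $\hat M_j$ lie in a compact set of matrices with positive eigenvalues. Hence $|(\mathbb I-\kappa\hat M_j)^k|\le Ce^{-c\kappa k}$ for large $n$. Within an epoch, $\hat M_j$ is constant and is known at the initial index $i$ of that epoch, where $i=j_0$ for the first epoch. Burkholder's inequality gives
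$$\|s_j\|_p\le Ce^{-c\kappa(j-i)}\|s_i\|_p+C.$$
Over a whole epoch, $\kappa(j-i)\sim\sqrt n/q\to\infty$. Induction over epochs proves the moment bound.

Let $M_t$ be defined like $\hat M_j$, with $\Lambda_t$ in place of $\hat\Lambda_j$. By Lemmas 1 and 2 and (P), as step processes in $\mathbb L^2$,
$$\hat M_j\to M_t,\qquad\kappa^{-1}\mathbb E_{j-1}[\chi_j\chi_j^\top]\to N_t:=\begin{pmatrix}2\Sigma_t&-\Sigma_tA\\-A\Sigma_t&A\Sigma_tA\end{pmatrix}.$$
By (5), the increment $s_js_j^\top-s_{j-1}s_{j-1}^\top$ equals
$$-\kappa(\hat M_js_{j-1}s_{j-1}^\top+s_{j-1}s_{j-1}^\top\hat M_j^\top)+\mathbb E_{j-1}[\chi_j\chi_j^\top],$$
plus a martingale difference of $L^2$ norm $O(\sqrt\kappa)$, plus a term of $L^1$ norm $o(\kappa)$.

Sum this relation, and also (5), and multiply by $n^{-1/2}=\Delta/\kappa$. The telescoping terms are $O(n^{-1/2})$ and the martingales are $O(n^{-1/4})$. With $\mathcal L_uS=M_uS+SM_u^\top$, we obtain, for each $t$ and in $L^1$,
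$$\int_0^tM_us_u^n\,du\to0,\qquad\int_0^t\big(\mathcal L_u(s_u^ns_u^{n\top})-N_u\big)du\to0.$$
Both integrands are bounded in $\mathbb L^2$. Step functions of time with bounded random coefficients are dense in $\mathbb L^2$. So the convergence persists after pairing the integrands with any process in $\mathbb L^2$.

Finally, $M_u$ and $\mathcal L_u$ have bounded inverses, and direct multiplication gives $\mathcal L_u\operatorname{diag}(\Pi_u,\Xi_u)=N_u$. This proves the limits for fixed $y$. The moment bound lets us replace $y$ by $y^n$. ∎

### 3.5 The central limit theorem

In (3), the sum of $\Delta_jX^\top A\Delta_jX$ is $\theta+O_{\mathbb P}(\sqrt\Delta+\tau_{j_0})$, and the boundary terms are $O_{\mathbb P}(n^{-1/2})$. These errors are $o_{\mathbb P}(n^{-1/4})$. After multiplication by $n^{1/4}$, four further contributions vanish:

- the drift in the middle term, by the first limit in Lemma 3;
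- the term with $\nu^1$, a martingale of order $\kappa L$;
- the term with $\nu^2$, of order $\kappa L$;
- the replacement of $P_j^-$ by $P_{j-1}$, which costs $O(\kappa)$.

Therefore $n^{1/4}(\hat\theta_n-\theta)=\sum_j\zeta_j+o_{\mathbb P}(1)$, where
$$\zeta_j=2n^{1/4}\big((Ae_{j-1}+P_{j-1})^\top\Delta_jX^c+P_{j-1}^\top\Gamma_j\nu_j^0\big).$$

We use Jacod's stable limit theorem [JS, Theorem IX.7.28] in the following form. For martingale differences $\zeta_j$, the sum converges stably to $(\int_0^1v_udu)^{1/2}\mathcal N$ if $\sum\mathbb E\zeta_j^4\to0$ and, for all $t$ and all square-integrable $(\mathcal G_t)$-martingales $H$,
$$\sum_{\tau_j\le t}\mathbb E_{j-1}\zeta_j^2\to\int_0^tv_udu,\qquad\sum_{\tau_j\le t}\mathbb E_{j-1}[\zeta_j\Delta_jH]\to0$$
in probability.

Here $\mathbb E\zeta_j^4\le C\Delta^2$. The two parts of $\zeta_j$ are conditionally uncorrelated. Lemmas 1–3, (P) and (4) give the variance condition with
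$$v=4\operatorname{tr}\big(\Sigma(A\Pi A+\Xi)\big)+4\operatorname{tr}(\Sigma\Xi)=8\operatorname{tr}(A\Sigma A\Pi).$$

For the last condition, write $d\langle W,H\rangle=\vartheta\,dt$ with $\vartheta\in\mathbb L^2$. The signal part of the sum tends to zero by Lemma 3 and by (P) applied to $\sigma\vartheta$.

For the noise part, Cauchy–Schwarz and density allow us to assume that $H_1$ is bounded and depends only on $\mathcal F$ and finitely many noise variables. Cells containing none of these variables contribute zero, by Lemma 1. The boundedly many other cells contribute $O(\sqrt\Delta)$.

All estimates depend on $\sigma$ only through its bounds. The limits use only Lemma 2 and (P), which also hold for $\sigma^n\to\sigma$. This proves Theorem 1, including the assertion for sequences. ∎

## 4. Proof of Theorem 2

We construct a vector field on the space of Brownian paths and noise values. It leaves every observation fixed and moves $\theta$ at asymptotic speed $\mathcal V$. Its divergence has the smallest variance compatible with Theorem 1. This forces the rescaled divergence to agree asymptotically with $Z_n$, and integration by parts becomes Stein's identity, conditionally on the data.

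Auxiliary notation from Section 3 is now released.

### 4.1 Reduction

Since $F$ is arbitrary, (B) is preserved under equivalent changes of measure on $\mathcal F$. It is also local: it holds for $X$ if, on each event of a countable cover, $X$ coincides with a process satisfying (B).

Let $\Theta$ apply to each coordinate a smooth bounded function with bounded positive derivative that is the identity on a large interval. Compose the coefficient functions with $\Theta$. Truncate the drift and remove it by Girsanov's theorem; in case (G), change only $B'$. The new model coincides with the old one on an event of probability arbitrarily close to one.

We may thus assume that:

- the drift is zero;
- the coefficients, their space derivatives, and $\boldsymbol\sigma^+$ or $\beta^+$ are bounded;
- $(\mathcal F_t)$ is generated by $W$ and the initial value (replace $F$ by a conditional expectation).

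Call $F$ *cylindrical* if it is a $C_b^1$ function of the initial value and finitely many values of $W$.

**Proposition 4.** *For every integer $K\ge1$ there are random variables $S_n$ such that*
$$\limsup_n\|S_n\|_2\le(\mathbb E\mathcal V)^{1/2}+CK^{-1/2},\tag{6}$$
*with $C$ independent of $K$, and*
$$\mathbb E\big[Fg_n(Y)\big(\mathcal V\varphi'(Z_n)-\varphi(Z_n)S_n\big)\big]\to0\tag{7}$$
*for all cylindrical $F$, all $\varphi\in C_b^1$, and all measurable $g_n$ with $|g_n|\le1$.*

*Proof of Theorem 2 from the proposition.* Apply (7) with $F=g_n=1$ and $\varphi_M(z)=M\tanh(z/M)$. With $Z=\sqrt{\mathcal V}\mathcal N$, Theorem 1 gives
$$\limsup_n\|S_n-\varphi_M(Z_n)\|_2^2\le\big((\mathbb E\mathcal V)^{1/2}+CK^{-1/2}\big)^2-2\mathbb E[\mathcal V\varphi_M'(Z)]+\mathbb E\varphi_M(Z)^2.$$
The right side tends to zero as $K,M\to\infty$.

Every tight sequence has a stably convergent subsequence [HL, Chapter 3]. So we may assume that $(g_n(Y),Z_n)$ converges stably to some $(g,Z)$. Replace $S_n$ by $\varphi_M(Z_n)$ in (7), pass to the limit, and let $K,M\to\infty$. Since $F$ is an arbitrary cylindrical variable,
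$$\mathbb E\big[g\,(\mathcal V\varphi'(Z)-Z\varphi(Z))\mid\mathcal F\big]=0.$$
Take $\varphi(z)=e^{ixz}$. The function $c(x)=\mathbb E[ge^{ixZ}\mid\mathcal F]$ then satisfies $c'(x)=-x\mathcal Vc(x)$. Hence $c(1)=c(0)e^{-\mathcal V/2}$, which is (B). ∎

It remains to prove Proposition 4. From now on $K$ is fixed, and limits are taken as $n\to\infty$. Constants $C_K$ may depend on $K$, while constants $C$ do not.

### 4.2 The field on one block

The least favourable direction is
$$\dot\Sigma=4(\Sigma A\Pi+\Pi A\Sigma),\qquad\text{for which}\quad\int_0^1\operatorname{tr}(A\dot\Sigma_t)dt=\mathcal V.$$
There is a continuous adapted process $y$ such that $\dot\sigma:=\partial_v\sigma[y]$ satisfies
$$\dot\sigma\sigma^\top+\sigma\dot\sigma^\top=\dot\Sigma.$$
To construct it, take the minimal-norm solution for the original coefficient, evaluated at the image of the state under $\Theta$. This solution is bounded, by surjectivity and compactness. Then multiply it by $\Theta'(V)^{-1}$. The process $\dot\sigma$ is bounded and continuous, and so is $\dot{\boldsymbol\sigma}:=\partial_v\boldsymbol\sigma[y]$ in case (M).

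Truncation, one-sided mollification and a diagonal argument give adapted processes $y^n$ with
$$y_0^n=(y^n)'_0=0,\qquad\|y^n\|_{C^2}\le L,\qquad\partial_v\sigma[y^n]\to\dot\sigma\ \text{ in }\mathbb L^2.$$
In case (M) we also arrange $\partial_v\boldsymbol\sigma[y^n]\to\dot{\boldsymbol\sigma}$. Choose functions $\tilde\psi_l$, depending on $n$, with $\int\tilde\psi_lf_l=0$, $\|\tilde\psi_l\|_{C^1}\le L$, and $\tilde\psi_l\to\psi_l$ in $L^2(f_l)$.

Let $J=K^2$, $h=1/\lceil\sqrt n/K\rceil$ and $t_k=kh$. *Block* $k$ is $(t_{k-1},t_k]$. **In formulas for block $k$, coefficients without a time argument are evaluated at $t_{k-1}$.** On this block define
$$e_{k0}=h^{-1/2},\qquad e_{kj}(t)=\sqrt{2/h}\,\cos\frac{j\pi(t-t_{k-1})}h\quad(j\ge1),\qquad E_{kj}(t)=\int_{t_{k-1}}^te_{kj}(s)ds,$$
and extend these functions by zero. Put $w_{kj}=\int e_{kj}dW$. Then
$$W_t-W_{t_{k-1}}=\sum_{j=0}^Jw_{kj}E_{kj}(t)+\rho_k(t),\qquad\mathbb E|\rho_k(t)|^2\le Ch/J.\tag{8}$$
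Both $\rho_k$ and the $E_{kj}$ with $j\ge1$ vanish at $t_k$.

For $1\le j\le J$, define $z_{kj}\in\mathbb R^d$ and two matrices by
$$z_{kj}^l=\sum_{t\in\mathcal T_{n,l}}\tilde\psi_l(\epsilon_t^l)E_{kj}(t),\qquad R^{(j)}=(j\pi/K)^2R,\qquad Q_j=(\Sigma+R^{(j)})^{-1}.$$
For $j,j'\ge1$ we have $\int E_{kj}E_{kj'}=\delta_{jj'}(h/j\pi)^2$. So (A2) gives, uniformly in $k$,
$$\operatorname{Cov}(z_{kj},z_{kj'})=\delta_{jj'}(R^{(j)})^{-1}+o(1).\tag{9}$$
The joint fourth cumulants of these variables are $O(nh^3L^4)=o(1)$.

Define
$$p_{kj}=Q_j(\sigma w_{kj}+R^{(j)}z_{kj}),\qquad a_{kj}=\dot\sigma^\top z_{kj}-\tfrac12\sigma^\top Q_j\dot\Sigma\,(p_{kj}+z_{kj}).$$
The $a_{kj}$ are martingale differences in $k$, with $\|a_{kj}\|_4\le C_K$. Omitting indices, $p-z=Q_j\sigma(w-\sigma^\top z)$ and $z^\top\dot\sigma\sigma^\top z=\frac12z^\top\dot\Sigma z$. These two relations give the key identity
$$a^\top w-z^\top(\dot\sigma w+\sigma a)=-\tfrac12\,p^\top\dot\Sigma\,p.\tag{10}$$

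### 4.3 Joining the blocks

Let $D$ be the Malliavin derivative with respect to $W$, with the noise and the initial value held fixed. Write $D_\xi F=\int_0^1D_sF\,\xi_sds$. We use the chain rule, the formula for differentiating Itô integrals, and the duality between $D$ and the Skorokhod integral $\delta$ [N, Chapter 1].

Call a process *negligible* if on block $k$ it has the form $\gamma_t+\sum_{j=0}^J\gamma_t^ja_{kj}$, where $a_{k0}$ is specified in Lemma 5. The coefficients must depend only on $\mathcal F_{t_k}$ and the noise of earlier blocks, and must satisfy
$$\sum_k\sup_{t\in(t_{k-1},t_k]}\Big(\|\gamma_t\|_2^2+\sum_j\|\gamma_t^j\|_4^2\Big)\to0.$$

The following criterion will suffice. Suppose an adapted integrand tends to zero in $\mathbb L^p$, with $p\in\{2,4\}$. Then its integrals over $(t_{k-1},t]$, against $dW$ or against $e_{kj}ds$, satisfy $\sum_k\sup_t\|\cdot\|_p^2\to0$. This follows from the Burkholder–Davis–Gundy, Cauchy–Schwarz and Minkowski inequalities.

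**Lemma 5.** *There are $\mathcal F_{t_{k-1}}$-measurable matrices $M_k$ with $|M_k|\le C$, and a process $\xi^{\rm ad}$, such that with $a_{k0}=M_kw_{k0}$ the field*
$$\xi=\xi^{\rm ad}+\sum_k\sum_{j=0}^Ja_{kj}e_{kj}$$
*has the following properties.*

*(i) On block $k$, $\xi_t^{\rm ad}$ depends only on $\mathcal F_t$ and the noise of earlier blocks. Moreover $h\|\xi^{\rm ad}\|_{\mathbb L^2}^2\to0$.*

*(ii) $D_\xi\sigma_t\to\dot\sigma_t$ in $\mathbb L^2$.*

*(iii) On block $k$,*
$$D_\xi X_t=\sum_{j=1}^J(\dot\sigma w_{kj}+\sigma a_{kj})E_{kj}(t)+\dot\sigma\rho_k(t)+\text{negligible}.\tag{11}$$

*Proof in case (M).* Let $\mathcal J_t$ solve the linearized equation on block $k$, starting from $\mathbb I$ at $t_{k-1}$. Given $\mathcal F_{t_{k-1}}$, both $\mathcal J_t-\mathbb I$ and $\mathcal J_t^{-1}-\mathbb I$ are $O(\sqrt h)$ in every $L^p$. The formula for the Malliavin derivative of a diffusion [N, Sections 2.2–2.3] gives
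$$D_\xi U_t=\mathcal J_t\Big(D_\xi U_{t_{k-1}}+\int_{t_{k-1}}^t\mathcal J_s^{-1}\boldsymbol\sigma_s\xi_s\,ds\Big).$$
Put $\mathbf y=(0,y^n)$ and $m_k=D_\xi U_{t_k}-\mathbf y_{t_k}$, so that $m_0=0$. Define recursively
$$M_k=-\boldsymbol\sigma^+\dot{\boldsymbol\sigma},\qquad\xi_t^{\rm ad}=-h^{-1}\boldsymbol\sigma_t^+\mathcal J_tm_{k-1}.$$
Then
$$D_\xi U_t=\frac{t_k-t}h\mathcal J_tm_{k-1}+\mathcal J_t\mathbf y_{t_{k-1}}+\sum_{j=0}^J\Big(\int_{t_{k-1}}^t\mathcal J_t\mathcal J_s^{-1}\boldsymbol\sigma_se_{kj}(s)ds\Big)a_{kj}.$$
The matrix multiplying $a_{kj}$ is $\boldsymbol\sigma E_{kj}(t)+o(\sqrt h)$ in $L^4$, uniformly in $k$ and $t$. Also
$$\mathcal J_t\mathbf y_{t_{k-1}}=\mathbf y_t+O(Lh)+\int_{t_{k-1}}^t\partial\boldsymbol\sigma_s[\mathcal J_s\mathbf y_{t_{k-1}}]\,dW_s.$$
The last integrand differs from $\partial_v\boldsymbol\sigma_s[y_s^n]$ by $O(L\sqrt h)$ in $L^2$. Its difference from $\dot{\boldsymbol\sigma}_{t_{k-1}}$ therefore tends to zero in $\mathbb L^2$.

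Insert (8). The terms with $j=0$ cancel by the choice of $M_k$, leaving
$$D_\xi U_t=\frac{t_k-t}h\mathcal J_tm_{k-1}+\mathbf y_t+\sum_{j=1}^J(\dot{\boldsymbol\sigma}w_{kj}+\boldsymbol\sigma a_{kj})E_{kj}(t)+\dot{\boldsymbol\sigma}\rho_k(t)+\text{negligible}.$$
The negligible term does not involve $m_{k-1}$, and its value at $t_k$ is $m_k$. Thus $\sum_k\|m_k\|_2^2\to0$. This proves (i) and shows that the first term is negligible too. The first $d$ coordinates give (iii). Finally $D_\xi U-\mathbf y\to0$ in $\mathbb L^2$, which gives (ii).

*Proof in case (G).* Here $D_\xi V_t=(\mathcal K\xi)_t$, where
$$(\mathcal K\xi)^i_t=\int_0^t(t-s)^{H_i-1/2}\xi_s^i\,ds,\qquad i\le r.$$
This involves only the $B$-coordinates of $\xi$. There is an adapted $u^n$ with $|u^n|\le CL$ and $\mathcal Ku^n=y^n$. Its $i$th coordinate is a constant multiple of the fractional integral of order $3/2-H_i$ of $(y^{n,i})''$.

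Put $m_k=D_\xi X_{t_k}$. In the coordinates $(B,B')$, define
$$\xi_t^{\rm ad}=(u_t^n,\,-h^{-1}\beta_t^+m_{k-1}),\qquad M_kw=(0,\,-\beta^+\dot\sigma w).$$
For $s$ in block $k$,
$$D_\xi V_s=y_s^n+\upsilon_s+\sum_{j=1}^J\mathcal K(a_{kj}e_{kj})_s,\qquad\upsilon_s=\sum_{k'<k}\sum_{j=1}^J\mathcal K(a_{k'j}e_{k'j})_s .$$
The map $a\mapsto\mathcal K(ae_{kj})_s$ is deterministic and has norm $O(h^{\min_iH_i})$.

Let $\mathsf k^i_s(u)=(s-u)^{H_i-1/2}1\{u<s\}$. By martingale orthogonality,
$$\mathbb E|\upsilon_s|^2\le C_K\sum_i\sum_{k'}\sum_{j\ge1}\langle\mathsf k_s^i,e_{k'j}\rangle^2.$$
The inner double sum is the squared $L^2$ distance from $\mathsf k_s^i$ to its block averages. It is bounded and tends to zero. Thus $\upsilon\to0$ in $\mathbb L^2$, and (ii) follows.

Differentiating the Itô integral gives
$$D_\xi X_t=m_{k-1}+\int_{t_{k-1}}^t\sigma_s\xi_s\,ds+\int_{t_{k-1}}^t\partial_v\sigma_s[y_s^n+\upsilon_s]\,dW_s+\sum_{j=1}^J\gamma_t^ja_{kj}.$$
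Each $\gamma^j$ is an Itô integral over $(t_{k-1},t]$ with integrand $O(h^{\min_iH_i})$. The anticipating factors $a_{kj}$ remain outside these integrals. The contribution of $u^n$ to the first integral is $O(Lh)$. By the criterion above,
$$D_\xi X_t=\frac{t_k-t}hm_{k-1}+\sum_{j=0}^J\sigma a_{kj}E_{kj}(t)+\dot\sigma(W_t-W_{t_{k-1}})+\text{negligible}.$$
Again the terms with $j=0$ cancel, and evaluation at $t_k$ gives $\sum_k\|m_k\|_2^2\to0$. This proves (i) and (iii). ∎

### 4.4 Integration by parts with the data fixed

Index the observations by $i=(l,t)$. Write $\psi_i=\psi_l(\epsilon_i)$, $\tilde\psi_i=\tilde\psi_l(\epsilon_i)$ and $\partial_i=\partial/\partial\epsilon_i$. Define
$$\eta_i=-D_\xi X_t^l,\qquad\nabla=D_\xi+\sum_i\eta_i\partial_i .$$
Then $\nabla Y_i=0$ for every $i$. Put
$$S_n=n^{-1/4}\Big(\delta(\xi)+\sum_i(\psi_i\eta_i-\partial_i\eta_i)\Big).$$
The process $\xi^{\rm ad}$ is adapted. For fixed noise, $a_{kj}$ is affine in $w_{kj}$ with bounded $\mathcal F_{t_{k-1}}$-measurable coefficients. Hence $\xi$ lies in the domain of $\delta$, and
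$$\delta(\xi)=\int_0^1\xi^{\rm ad}_t\cdot dW_t+\sum_k\sum_{j=0}^J\Big(a_{kj}^\top w_{kj}-\operatorname{tr}\frac{\partial a_{kj}}{\partial w_{kj}}\Big).\tag{12}$$

With the other variables fixed, $\eta_i$ is affine in $\tilde\psi_i$, so it is a $C_b^1$ function of $\epsilon_i$. Malliavin duality and ordinary integration by parts in each $\epsilon_i$ give $\mathbb E\nabla\Phi=n^{1/4}\mathbb E[\Phi S_n]$ for
$$\Phi=F\,g(Y)\,\varphi\big(n^{1/4}(\theta-T(Y))\big),\qquad g,T\in C_b^1.$$
Since $\nabla Y=0$, the resulting identity contains no derivatives of $g$ or $T$. By almost sure approximation and dominated convergence, it extends to bounded measurable $g$ and measurable $T$. Taking $T=\hat\theta_n$ gives
$$\mathbb E\big[g_n(Y)\big(F\varphi'(Z_n)D_\xi\theta+n^{-1/4}\varphi(Z_n)D_\xi F\big)\big]=\mathbb E\big[g_n(Y)F\varphi(Z_n)S_n\big].$$

By Lemma 5(ii), $D_\xi\theta\to\int_0^1\operatorname{tr}(A\dot\Sigma_t)dt=\mathcal V$ in $L^1$.

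Also $\|\int_0^t\xi_sds\|_2=o(n^{1/4})$ for each $t$. For $\xi^{\rm ad}$ this is Lemma 5(i). For the remaining part, complete blocks contribute the $L^2$-bounded martingale $\sum_k\sqrt h\,a_{k0}$, and the incomplete block contributes $O(\sqrt h)$. Thus $n^{-1/4}D_\xi F\to0$ in $L^2$, and (7) follows.

### 4.5 The variance of the divergence

**Lemma 6.** *Fix a block $k$ and let $z=(z_{kj})_{1\le j\le J}$. For observations $i$ in this block, let $\eta_i=\eta_i^0+\eta_i^1\cdot z$ with constant coefficients. Put $|\eta|^2=\sum_i(|\eta_i^0|^2+|\eta_i^1|^2)$. Then*
$$\delta_\epsilon(\eta):=\sum_i(\psi_i\eta_i-\partial_i\eta_i)$$
*is centred and satisfies $\|\delta_\epsilon(\eta)\|_2\le C_K|\eta|$. It differs from $\sum_i\tilde\psi_i\eta_i-\mathbb E\sum_i\tilde\psi_i\eta_i$ by $o(1)|\eta|$ in $L^2$, uniformly in $k$.*

*Proof.* The claims are clear for the part $\eta^0$. By linearity, it remains to treat $\eta_i=c_i\sum_{i'}c'_{i'}\tilde\psi_{i'}$, where $|c'|_2\le C_K$ and $|c'|_\infty\le C\sqrt h$. Then
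$$\delta_\epsilon(\eta)=\sum_{i\ne i'}c_ic'_{i'}\psi_i\tilde\psi_{i'}+\sum_ic_ic_i'(\psi_i\tilde\psi_i-\partial_i\tilde\psi_i).$$
The terms of the diagonal sum are independent and centred, so its norm is at most $C\sqrt hL^2|c|_2$. The same bound holds for the centred diagonal part of $\sum_i\tilde\psi_i\eta_i$.

In the off-diagonal sum, terms with different unordered index pairs are orthogonal. Its norm is therefore at most $C_K|c|_2$. Replacing $\psi_i$ by $\tilde\psi_i$ changes it by at most $C_K|c|_2\max_l\|\psi_l-\tilde\psi_l\|_{L^2(f_l)}$. ∎

We apply Lemma 6 on each block, conditionally on $\mathcal F$ and the earlier noise. By (11) and (12), $n^{1/4}S_n$ splits into three parts. Each is a sum of martingale differences over blocks.

*Negligible terms.* By Lemma 5(i), $n^{-1/4}\int\xi^{\rm ad}\cdot dW\to0$ in $L^2$. A block contains at most $Cnh\le CK\sqrt n$ observations. By Lemma 6, the negligible term in (11) therefore contributes $o(1)$ to $\|S_n\|_2$.

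*The constant mode and the tail.* The term $j=0$ in (12) has second moment at most $C$ per block. By (8), the term $\dot\sigma\rho_k$ in (11) contributes at most $Cnh\cdot h/J\le C$ per block. There are about $\sqrt n/K$ blocks, so these terms contribute at most $CK^{-1/2}$ to $\limsup\|S_n\|_2$.

*The main term.* Let $\eta$ come from the first sum in (11). Then $\mathbb E|\eta|^2\le C_K$, and
$$\sum_i\tilde\psi_i\eta_i=-\sum_{j=1}^Jz_{kj}^\top(\dot\sigma w_{kj}+\sigma a_{kj}).$$
The mean of this expression over the noise is $\mathcal F_{t_{k-1}}$-measurable, as are the traces in (12). Add the terms $1\le j\le J$ of (12), and use Lemma 6 and (10). Up to a martingale difference that is uniformly $o(1)$ in $L^2$, the contribution of block $k$ is the conditionally centred version of
$$-\tfrac12\sum_{j=1}^Jp_{kj}^\top\dot\Sigma\,p_{kj}.$$

By (9), the $p_{kj}$ have conditional covariances $\delta_{jj'}Q_j+o(1)$, and their fourth cumulants vanish asymptotically. The conditional variance of this sum is therefore
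$$\tfrac12\sum_{j=1}^J\operatorname{tr}\big((Q_j\dot\Sigma)^2\big)+o(1).$$

To evaluate it, change coordinates linearly so that $R=\mathbb I$ and $\Sigma=\operatorname{diag}(s_a^2)$. The matrices $\Sigma,R,\Pi,\dot\Sigma$ transform by the same congruence and $A$ by the dual one, so the traces are unchanged. Now $\Pi=\operatorname{diag}(s_a)$ and $\dot\Sigma_{ab}=4s_as_b(s_a+s_b)A_{ab}$. By monotonicity,
$$\begin{aligned}\tfrac12\sum_{j=1}^J\operatorname{tr}\big((Q_j\dot\Sigma)^2\big)&\le\frac K{2\pi}\sum_{a,b}\int_0^\infty\frac{\dot\Sigma_{ab}^2\,dx}{(s_a^2+x^2)(s_b^2+x^2)}\\&=K\sum_{a,b}\frac{\dot\Sigma_{ab}^2}{4s_as_b(s_a+s_b)}=K\operatorname{tr}(A\dot\Sigma).\end{aligned}$$
Since $Kn^{-1/2}\sim h$, the main part of $S_n$ has second moment at most
$$h\sum_k\mathbb E\operatorname{tr}(A\dot\Sigma_{t_{k-1}})+o(1)\to\mathbb E\mathcal V.$$
This proves (6), and with it Proposition 4 and Theorem 2. ∎

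## 5. Proofs of the Corollary and Theorem 3

**Proof of the Corollary.** Apply (B) to $xA$ with $F=1$, and replace $\mathcal V$ by its consistent estimator. Taking the supremum over $g_n$ gives
$$\mathbb E[e^{ixZ_n}\mid Y]-e^{-x^2\hat{\mathcal V}_n/2}\to0\quad\text{in }L^1$$
for each $x$. This proves (a).

For (b), note that
$$\mathbb E[\ell(n^{1/4}(T_n-\theta))\mid Y]\ge\inf_x\mathbb E[\ell(x-Z_n)\mid Y].$$
The translates of $\ell$ are uniformly bounded and equicontinuous. By (a), the right side converges in probability to $\inf_x\mathbb E[\ell(x-\sqrt{\mathcal V}\mathcal N)\mid\mathcal F]$. By Anderson's lemma the infimum is attained at $x=0$. Taking expectations proves (b).

For (c), pass to a subsequence along which $(n^{1/4}(T_n-\hat\theta_n),Z_n)$ converges stably to $(\mathcal R,Z)$. Apply (B) to multiples of $A$, with $g_n=\exp(ixn^{1/4}(T_n-\hat\theta_n))$. It follows that $Z$ has law $N(0,\mathcal V)$ given $(\mathcal F,\mathcal R)$. The limit in question is $\mathcal R-Z$. ∎

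**Proof of Theorem 3.** By the assertion for sequences in Theorem 1,
$$\mathsf R_n(\hat\theta_n,X^n)\to\mathbb E\,\ell(\sqrt{\mathcal V}\mathcal N)$$
whenever $X^n\in\mathcal U_{\delta_n}$ and $\delta_n\to0$. A diagonal argument gives the second equality in the theorem.

For the lower bound, we show that every $\mathcal U_\delta$ contains a process with property (B). The symmetric matrices with spectrum in $[1/C_0,C_0]$ form a compact convex set. Approximate $\Sigma$ in $\mathbb L^2$ by an adapted step process taking finitely many values in this set, and then take a backward moving average. This gives a continuous adapted process $\bar\Sigma$, within $\delta/2$ of $\Sigma$, with only finitely many possible paths $\bar\Sigma^{(1)},\dots,\bar\Sigma^{(N)}$.

Regard the additional Brownian motion $B$ as a symmetric matrix, and put
$$\Sigma'_t=\bar\Sigma_t+\varepsilon\arctan(B_t),$$
with $\arctan$ applied entrywise. For small $\varepsilon>0$, the corresponding $X'$ lies in $\mathcal U_\delta$.

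On the event $\{\bar\Sigma=\bar\Sigma^{(i)}\}$, the process $X'$ coincides with a model of class (G). That model has all Hurst indices equal to $1/2$, $\alpha=0$, and
$$\beta(t,v)=\big(\bar\Sigma_t^{(i)}+\varepsilon\arctan v\big)^{1/2}.$$
By Theorem 2 and locality, $X'$ satisfies (B). Part (b) of the Corollary gives
$$\liminf_n\inf_T\mathsf R_n(T,X')\ge\mathbb E\,\ell(\sqrt{\mathcal V'}\mathcal N),$$
where $\mathcal V'$ is computed from $\Sigma'$. As $\delta\to0$, $\mathcal V'\to\mathcal V$ in probability. This proves the lower bound and the theorem. ∎
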